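# Fox's trapezoidal conjecture holds for almost all alternating links and for all alternating 3-braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Fox's trapezoidal conjecture holds, for every choice of orientation, for all but a fraction $\exp(-n^c)$ of the prime alternating links with $n$ crossings. The proof rests on a zero-free sector for the Alexander polynomial of an arbitrary alternating link. By a separate argument we prove the conjecture for every closed alternating 3-braid. In both cases we also obtain the Hirasawa–Murasugi strengthening.

## 1. Introduction

Let $L$ be an oriented non-split alternating link. Up to a unit, $\Delta_L(-t)$ equals a polynomial
$$P(t)=a_0+a_1t+\dots+a_rt^r$$
with nonnegative integer coefficients, $a_0>0$ and $a_j=a_{r-j}$ [Cr]. Fox's conjecture [Fo], in its usual form for links, says that these coefficients are *trapezoidal*:
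$$a_0<\dots<a_i=\dots=a_{r-i}>\dots>a_r\qquad\text{for some } i\le r/2 .$$
Hirasawa and Murasugi [HM] conjectured in addition that the central plateau has at most $|\operatorname{sig}L|+1$ terms, where $\operatorname{sig}$ is the signature. Stoimenow [St2] conjectured that the sequence is log-concave.

### Previous results

Fox's conjecture is known for two-bridge links (Hartley), for a class of arborescent links (Murasugi), and for knots of genus at most two (Ozsváth–Szabó, Jong) and at most four (Stoimenow). See the survey in [AJK].

Hafner, Mészáros and Vidinas [HMV] proved log-concavity for special alternating links. Kálmán, Mészáros and Postnikov [KMP] placed that case in the setting of flat vector arrangements. There Gao and Yuan proved trapezoidality [GY1] and then log-concavity [GY2]; see also [Se]. On the side of links, these results concern only the special alternating case.

Azarpendar, Juhász and Kálmán [AJK] treated diagrammatic Murasugi sums of special alternating links in which every sum has length less than three (see also [MSV]). They also treated links with one dominant twist region. They singled out alternating 3-braids as the simplest non-special class, and proved weaker inequalities for them. Apart from the cases just listed, the conjecture was known for 3-braids with at most three pairs of syllables (Alrefai–Chbili) and for $(\sigma_1\sigma_2^{-1})^n$ (AlSukaiti–Chbili). Saurabh [Sa] settled four-strand Turk's head links, and Boninger [Bo] proved trapezoidality of certain related sequences.

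To my knowledge, the conjecture was not known for any class of alternating links of positive density.

### New results

We count links as unoriented link types.

**Theorem 1.** *There is $c>0$ with the following property. For all large $n$, all but a fraction $\exp(-n^c)$ of the prime alternating links with $n$ crossings satisfy, for every orientation,*
$$a_0<a_1<\dots<a_{\lfloor r/2\rfloor}.$$
*In particular they satisfy the conjectures of Fox and of Hirasawa–Murasugi. They also satisfy $r\ge cn$ and*
$$a_j^2>a_{j-1}a_{j+1}\qquad\text{for}\qquad 3n/\log n\le j\le r-3n/\log n .$$

Theorem 1 follows from a criterion for a single diagram. Let $D$ be a connected reduced alternating diagram with $n\ge2$ crossings.

* Let $k$ be the largest number of sides of a face of $D$.
* Let $\operatorname{ind}$ be the Alexander numbering of the faces. It increases by one when we cross the oriented link from right to left. Put $H=\max\operatorname{ind}-\min\operatorname{ind}$. For every orientation, $H$ is at most the diameter of the dual graph of $D$.
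* A *hook* is a bigon face and a triangular face that share an edge. It involves three crossings. Hooks are *disjoint* if they share no crossing.

**Theorem 2.** *There is an absolute constant $C_0$ such that, if $D$ has at least $C_0(kH)^2\log n$ pairwise disjoint hooks, then $a_0<a_1<\dots<a_{\lfloor r/2\rfloor}$.*

Closed 3-braids have very large faces and may have long plateaus, so Theorem 2 does not apply to them. We treat them exactly.

**Theorem 3.** *Every non-split closure of an alternating 3-braid satisfies the conjectures of Fox and of Hirasawa–Murasugi. Consequently, Fox's conjecture holds for every non-split alternating link of braid index at most three.*

We do not prove Fox's conjecture in full. Theorem 1 counts links with any number of components, and it does not imply the corresponding density statement for knots alone. Theorems 2 and 3 apply to knots and links alike.

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line.

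## 2. A zero-free sector

**Proposition 2.1.** *For every connected reduced alternating diagram, $P(t)\ne0$ whenever $|\arg t|<\varphi$, where*
$$\varphi=\frac{2\pi}{kH}.$$

*Proof.* Direct each edge of $D$ from its undercrossing end to its overcrossing end. At each corner of a face, one edge belongs to the understrand and the other to the overstrand. So the boundary of every face is a directed cycle.

A crossing $u$ has two outgoing edges, one on each side of the oriented overstrand. Let $u_\ell$ and $u_r$ be the heads of the left and right edge. The Alexander matrix of the Wirtinger presentation, evaluated at $-t$, is
$$(Mf)(u)=t\,\bigl(f(u)-f(u_\ell)\bigr)+\bigl(f(u)-f(u_r)\bigr).$$
Up to a unit, $P(t)$ is the minor of $M$ obtained by deleting the row and column of one crossing $u_0$. This is Crowell's model [Cr]. By the matrix-tree theorem it also gives
$$r\le n-1,\qquad P(1)\le 2^n. \tag{1}$$

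Give an edge lying between faces $F$ and $F'$ the weight $t^{\operatorname{ind}F}+t^{\operatorname{ind}F'}$. At $u$, the two faces to the right of the overstrand have indices $h-1,h$ for some $h=h(u)$, and the two to the left have indices $h,h+1$. So the right and left outgoing edges have weights $(1+t)t^{h-1}$ and $(1+t)t^{h}$. Summing first over edges and then over faces gives
$$\sum_u(1+t)\,t^{h(u)-1}\,\overline{f(u)}\,(Mf)(u)=\sum_F t^{\operatorname{ind}F}E_F, \tag{2}$$
where
$$E_F=\sum_{(u\to v)\in\partial F}\overline{f(u)}\,\bigl(f(u)-f(v)\bigr).$$

Suppose that $F$ has $d$ sides. By Fourier expansion on $\mathbb Z/d$, the number $E_F$ is a nonnegative combination of the numbers $1-\omega$ with $\omega^d=1$ and $\omega\neq1$. Thus $E_F=0$ only if $f$ is constant on $\partial F$, and otherwise
$$|\arg E_F|\le\pi/2-\pi/k.$$

Now let $|\arg t|<\varphi$ and suppose that $P(t)=0$. Then there is $f\ne0$ with $f(u_0)=0$ and $(Mf)(u)=0$ for all $u\ne u_0$. The left side of (2) vanishes.

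The arguments of the numbers $t^{\operatorname{ind}F}$ lie in an interval of length $H|\arg t|<2\pi/k$. So all terms on the right of (2) lie in a sector of opening less than $\pi$, and each must vanish. Hence $f$ is constant, and therefore zero. This is a contradiction. ∎

## 3. Hooks

Fix a family of disjoint hooks. Star the two faces of one of them, and discard that hook. Let $m$ be the number of remaining hooks, and assume $m\ge20$.

A *state* is a bijection from the crossings to the unstarred faces that sends each crossing to an incident face. Its *exponent* is the number of crossings sent to a face on the left of the understrand. For alternating diagrams Kauffman's state sum has no cancellation [Ka, OS]. Thus $a_j$ is the number of states of *degree* $j$, where the degree is the exponent minus its minimum over all states.

Suppose that a state sends the two ends of an edge to the two faces along that edge. We may then *swap* the two faces. At the undercrossing end of the edge, these faces lie on opposite sides of the understrand. At the other end they lie on the same side. So a swap changes the degree by exactly $\pm1$.

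Call two states equivalent if they agree outside the hooks and, for each hook, use the same set of three faces at its three crossings. Each equivalence class is a product of $m$ *local sets*, one for each hook.

**Lemma 3.1.** *A local set has at most four elements. Each element differs by a swap from another element of the same set.*

*Proof.* Let the bigon $B$ have crossings $u,v$, and let the triangle $T$ have crossings $u,v,w$. These three crossings must receive $B$, $T$ and one further face $F$. The possible images of $(u,v,w)$ are
$$(B,T,F),\quad (T,B,F),\quad (F,B,T),\quad (B,F,T).$$
The first two differ by a swap along the common edge of $B$ and $T$. In the third, $F$ is one of the two other faces at $u$. So it lies across the second edge of $B$ or across the edge $uw$ of $T$, and we can swap along that edge. The fourth case is symmetric. ∎

**Lemma 3.2.** *We have $r\ge m$. For $0<t\le1$ and $|\theta|\le\pi$,*
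$$|P(te^{i\theta})|\le P(t)\,e^{-mt\theta^2/80}. \tag{3}$$
*For every $j\ge0$,*
$$a_{j+1}\ge2\Bigl(a_j-4^m\sum_{i\le j-m/10}a_i\Bigr). \tag{4}$$

*Proof.* By Lemma 3.1, each class contributes to $P$ a monomial times a product of $m$ polynomials $p$. Each $p$ has nonnegative integer coefficients, has $p(1)\le4$, and has nonzero constant and linear terms. This gives $r\ge m$. It also gives
$$|p(te^{i\theta})|^2\le p(t)^2-2t(1-\cos\theta)\le p(t)^2\Bigl(1-\frac{t\theta^2}{4\pi^2}\Bigr),$$
and (3) follows.

Call a hook *raised* in a state if its contribution to the exponent is not the minimum over its local set. Consider the states of degree $j$.

A state with at least $m/10$ raised hooks is equivalent to a state of degree at most $j-m/10$. A class has at most $4^m$ elements. So there are at most $4^m\sum_{i\le j-m/10}a_i$ such states.

Each remaining state has at least $9m/10$ unraised hooks. A swap at any one of them produces a state of degree $j+1$ with fewer than $m/10+1$ raised hooks. Each such state is produced at most $3(m/10+1)$ times. Since $9m/10\ge6(m/10+1)$ for $m\geq 20$, we obtain (4). ∎

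## 4. Proof of Theorem 2

For $t>0$, let $X$ be the random variable with
$$\Pr(X=j)=a_jt^j/P(t).$$
Let $\mu=\mu(t)$ be its mean and $v$ its variance, and put $\psi(\theta)=\mathbb E\,e^{i\theta(X-\mu)}$. The function $\mu$ is continuous and increasing, with $\mu(0+)=0$ and $\mu(1)=r/2$. By (1), $v\le n^2$.

### Two analytic lemmas

The reflection argument in the next lemma is due to Michelen and Sahasrabudhe [MS]. The coefficient estimate is the classical one for typically real functions.

**Lemma 4.1.** *For every $t>0$ and $|\theta|\le\varphi/10$,*
$$\psi(\theta)=\exp\Bigl(-\tfrac12v\theta^2(1+\varepsilon(\theta))\Bigr)\qquad\text{with}\quad|\varepsilon(\theta)|\le5|\theta|/\varphi .$$

*Proof.* By Proposition 2.1, $\kappa(z)=\log P(e^z)$ is analytic in the strip $|\operatorname{Im}z|<\varphi$. Put $U(x,y)=\operatorname{Re}\kappa(x+iy)$, and fix $0<b<\varphi/2$. On the strip $0\le y\le b$, consider the harmonic function
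$$U(x,y)-U(x,2b-y).$$
It vanishes for $y=b$. It is nonnegative for $y=0$, because $P$ has nonnegative coefficients. It tends to zero uniformly as $x\to\pm\infty$. By the maximum principle it is nonnegative, so $U_y(x,b)\le0$. In other words,
$$\operatorname{Im}\kappa'(z)\ge0\qquad\text{for } 0<\operatorname{Im}z<\varphi/2.$$

Put $x=\log t$ and write $\kappa'(x+w)=\sum b_jw^j$. The $b_j$ are real, with $b_0=\mu$ and $b_1=v$. For $j\geq1$ and $\rho<\varphi/2$,
$$b_j\rho^j=\frac2\pi\int_0^\pi\operatorname{Im}\kappa'(x+\rho e^{i\alpha})\sin j\alpha\,d\alpha .$$
Since $|\sin j\alpha|\le j\sin\alpha$ on $[0,\pi]$, we get $|b_j|\le jv(2/\varphi)^{j-1}$. So for $|w|\le\varphi/10$,
$$\Bigl|\kappa(x+w)-\kappa(x)-\mu w-\tfrac12vw^2\Bigr|\le v|w|^2\sum_{j\ge1}\Bigl(\frac{2|w|}\varphi\Bigr)^j\le\frac{5v|w|^3}{2\varphi}.$$
Take $w=i\theta$. ∎

**Lemma 4.2.** *Let $V>0$, and let $g:\mathbb R\to\mathbb C$ satisfy:*

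* *$g(\theta)=\exp\bigl(-\frac12V\theta^2(1+\varepsilon(\theta))\bigr)$ with $|\varepsilon(\theta)|\le5|\theta|/\varphi$, for $|\theta|\le\varphi/10$;*
* *$\int_{|\theta|>\varphi/10}(1+\theta^2)|g(\theta)|\,d\theta\le V^{-2}$.*

*Then, uniformly over such $g$ and over $0<\varphi\le\pi$,*
$$\int_{\mathbb R}(1+y^2)\,\bigl|g(y/\sqrt V)-e^{-y^2/2}\bigr|\,dy\longrightarrow0\qquad\text{as }V\varphi^2\to\infty .$$

*Proof.* Take any sequence of data with $V\varphi^2\to\infty$. On $|y|\le\varphi\sqrt V/10$, the function $g(y/\sqrt V)$ is bounded in modulus by $e^{-y^2/4}$ and converges pointwise to $e^{-y^2/2}$. So dominated convergence applies there. Outside this interval, $g$ contributes at most $V^{3/2}V^{-2}\to0$, and the Gaussian tail also tends to zero. ∎

### Consequences for the coefficients

**Lemma 4.3.** *There is an absolute constant $C_1$ with the following properties.*

*(a) If $0<t\le1$, $mt\varphi^2\ge C_1\log n$, and $\mu(t)=j$ is an integer, then $a_j^2>a_{j-1}a_{j+1}$.*

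*(b) If $m\varphi^2\ge C_1\log n$, then for every $t>0$ there is an index $i$ with*
$$|i-\mu(t)|\le m/40\qquad\text{and}\qquad a_it^i\ge P(t)/(2n^2).$$

*Proof.* (a) Letting $\theta\to0$ in (3) gives $v\ge mt/40$. So $v\varphi^2$ is large when $C_1$ is large. For $\varphi/10\le|\theta|\le\pi$, inequality (3) gives $|\psi(\theta)|\le n^{-C_1/8000}$. Since $v\le n^2$, Lemma 4.2 applies to $g=\psi\,\mathbf 1_{[-\pi,\pi]}$ with $V=v$.

Write $p_i=\Pr(X=i)$. By Fourier inversion,
$$v^{3/2}(2p_j-p_{j-1}-p_{j+1})=\frac1{2\pi}\int v\Bigl(2-2\cos\frac y{\sqrt v}\Bigr)\,g\Bigl(\frac y{\sqrt v}\Bigr)\,dy .$$
The factor in front of $g$ lies between $0$ and $y^2$, and it tends to $y^2$ as $v\to\infty$. For large $C_1$, the right side is therefore close to $1/\sqrt{2\pi}$, and so it is positive. Thus
$$p_j>\tfrac12(p_{j-1}+p_{j+1})\ge\sqrt{p_{j-1}p_{j+1}},$$
which is the claim.

(b) Take $g(\theta)=\psi(\theta)e^{-m\theta^2/2}$ and $V=v+m\le2n^2$. The first hypothesis of Lemma 4.2 follows from Lemma 4.1. The integral in the second is at most $Ce^{-m\varphi^2/400}$. So for large $C_1$,
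$$\mathbb E\,e^{-(X-\mu)^2/(2m)}=\sqrt{\frac m{2\pi}}\int g(\theta)\,d\theta\ge\frac12\sqrt{\frac mV}\ge\frac1n .$$
Hence
$$\Pr(|X-\mu|\le m/40)\ge \frac1n-e^{-m/3200}\ge\frac1{2n}.$$
The variable $X$ takes at most $n$ values, so the claim follows. ∎

*Proof of Theorem 2.* Put $\tau=8^{-20}$. Choose $C_0$ so large that the hypothesis gives $m\tau\varphi^2\ge C_1\log n$ and $2^m>4n^2$.

*Indices $0\le j\le\mu(\tau)$.* We prove $a_{j+1}>a_j$ by induction on $j$. If $j<m/10$, this is immediate from (4).

Otherwise choose $t\le\tau$ with $\mu(t)=j-m/40$. Lemma 4.3(b) gives an index $i\in[j-m/20,\,j]$ with $a_it^i\ge P(t)/(2n^2)$. By the induction hypothesis,
$$a_j\ge a_i\ge\frac{P(t)}{2n^2}\,t^{-(j-m/20)} .$$
On the other hand, $\sum_{l\le j-m/10}a_l\le P(t)\,t^{-(j-m/10)}$. Therefore
$$4^m\sum_{l\le j-m/10}a_l\le2n^2\,4^m\,\tau^{m/20}a_j=2n^22^{-m}a_j<\frac{a_j}2 .$$
Now (4) gives $a_{j+1}>a_j$.

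*Indices $\mu(\tau)<j\le r/2$.* Here $j=\mu(t)$ for some $t\in(\tau,1]$, so $a_j^2>a_{j-1}a_{j+1}$ by Lemma 4.3(a).

For $j=\lfloor r/2\rfloor$, symmetry gives $a_{j+1}=a_{j-1}$ or $a_{j+1}=a_j$. In both cases $a_j>a_{j-1}$. For smaller $j$ in this range, the inequalities $a_{j+1}>a_j$ and $a_j^2>a_{j-1}a_{j+1}$ imply $a_j>a_{j-1}$. Downward induction completes the proof. ∎

## 5. Typical alternating links

**Proposition 5.1.** *There is $c>0$ such that, for large $n$, all but a fraction $\exp(-n^c)$ of the prime alternating links with $n$ crossings have a reduced alternating diagram with these properties:*

1. *every face has at most $n^{0.02}$ sides;*
2. *the dual graph has diameter at most $n^{0.28}$;*
3. *there are at least $cn$ disjoint hooks.*

We count links rather than diagrams, so we must account for flypes. We do this with the enumeration of Sundberg and Thistlethwaite. The method of passing estimates through a decomposition tree follows [CFGN].

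### Known facts

A *tangle* is the plane graph obtained from a prime reduced alternating diagram by deleting a small disc around one crossing and labelling the four ends. Its *closure* is obtained by putting that crossing back. The closure determines an alternating link up to mirror image. We write $|T|$ for the number of crossings of a tangle $T$.

Every tangle is of exactly one of four *kinds* [Tu, ST]:

* a single crossing;
* a horizontal sum of at least two tangles, none of which is a horizontal sum;
* a vertical sum of at least two tangles, none of which is a vertical sum;
* a polyhedral tangle: take the medial graph of a rooted 3-connected planar map, delete the root crossing, and substitute an arbitrary tangle for every other crossing.

Iterating gives a *decomposition tree* whose leaves are the crossings. The *template* of a non-leaf node is the closed diagram obtained by replacing each child with one crossing and taking the closure. For a sum, the template is the standard diagram of a $(2,d)$ torus link.

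Call a tangle *normal* if, in every sum in its tree, the single crossings come first. Each flype class of tangles contains exactly one normal tangle. We use three published results.

**(F1)** [ST] Let $\lambda=(101+\sqrt{21001})/40$. The number of flype classes of tangles with $n$ crossings is asymptotic to a constant times $\lambda^nn^{-5/2}$. The number of prime alternating links with $n$ crossings is at least $c\lambda^nn^{-7/2}$.

**(F2)** [Tu] The number $q_e$ of rooted 3-connected planar maps with $e$ edges is asymptotic to a constant times $4^e\,e^{-5/2}$.

**(F3)** [CFGN, §3] For each small $\epsilon>0$ and all large $e$, a uniformly random such map has diameter at most $e^{1/4+\epsilon}$ with probability at least $1-\exp(-e^{c\epsilon})$.

We also need a simple bound on degrees.

**Lemma 5.2.** *In a uniformly random rooted 3-connected map of any fixed size, the degree of the root face exceeds $d$ with probability at most $C\exp(-cd)$.*

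*Proof.* Let $N$ be the number of maps with $e$ edges whose root face has degree at least $d+3$. In such a map we can add $i$ chords from the root vertex across the root face in at least $\binom di$ ways. Facial cycles of a 3-connected map have no chords, so the result is simple and 3-connected.

Given $i$, the added chords can be recovered: they are the $i$ edges following the root edge around the root vertex. Hence, by (F2),
$$N\binom di\le q_{e+i}\le C4^iq_e .$$
Dividing by $4^i$ and summing over $i$ gives $N(5/4)^d\le C(d+1)q_e$. ∎

The faces of a medial graph correspond to the faces and vertices of the map. By duality and reversal of the root, Lemma 5.2 applies to all four faces at the root crossing of a polyhedral template. By rerooting, the probability that some face of the template has more than $d$ sides is at most $C\exp(-cd)$ times the size of the template.

### Proof of Proposition 5.1

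Choose a normal tangle $T$ at random, with probability $\lambda^{-|T|}/Z$. By (F1), the normalizing constant $Z$ and the mean $\mathbb E|T|$ are both finite.

Up to mirror image, every prime alternating link with $n$ crossings is the closure of a normal tangle with $n-1$ crossings. A set of such tangles with probability $p$ has $pZ\lambda^{n-1}$ elements. By (F1), it accounts for at most a fraction $Cn^{7/2}p$ of the links.

Call an event *negligible* if its intersection with $\{|T|=n-1\}$ has probability at most $\exp(-n^c)$, for some $c>0$ and all large $n$. It suffices to show that the failure of each of the three properties is negligible.

The weights $\lambda^{-|T|}$ are multiplicative. So the decomposition tree is a Galton–Watson tree whose types are the four kinds, with the following offspring laws.

* At a polyhedral node, the template is uniform given its size. Given the template, the children are independent copies of $T$.
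* At a sum node, the probability of having $p$ crossings followed by $q$ other summands, where $p+q\geq2$, is proportional to $\lambda^{-p}Y^q$. Here $Y$ is the total weight of the permitted non-crossing summands. Since $Z<\infty$, we have $Y<1$. So the number of children has an exponential tail.

The tree has at most $2|T|$ nodes, so its expected size is finite for every starting kind. This has two consequences. First, the mean offspring matrix has spectral radius less than one, so the depth of the tree has an exponential tail. Second, for any property $Q$ of tangles, a union bound over the nodes gives
$$\Pr(\text{the subtangle at some node has }Q)\le C\Pr(T\text{ has }Q). \tag{5}$$

**Step 1: sides of a tangle.** A tangle has four sides, one facing each of its outer faces. We claim that the number of crossings on a given side has an exponential tail.

The nodes that touch this side form a Galton–Watson process with finitely many types. The type of a node records its kind and which of its own sides is involved. The offspring numbers have exponential tails, by Lemma 5.2 and the description of sum nodes. The process is a subtree of the decomposition tree, so its expected size $z_i$ is finite for each starting type $i$.

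For small $\epsilon>0$,
$$e^\epsilon\,\mathbb E_i\exp\Bigl(2\epsilon\sum_{\text{children}}z_{\text{type}}\Bigr)=1+\epsilon(2z_i-1)+O(\epsilon^2)\le e^{2\epsilon z_i}.$$
Induction on the number of generations gives $\mathbb E_i\,e^{\epsilon\cdot\text{size}}\le e^{2\epsilon z_i}$. This proves the claim.

**Step 2: faces and diameter.** Put $K=n^{0.01}$. When $|T|=n-1$, every template has at most $n$ crossings. By (5), Step 1, Lemma 5.2 and (F3), the following hold outside a negligible event:

* the tree has depth at most $K$;
* each side of the subtangle at each node has at most $K$ crossings;
* each face of each template has at most $K$ sides;
* each 3-connected map in the tree has diameter at most $n^{0.26}$.

The last assertion is trivial for maps with at most $n^{1/4}$ edges, and (F3) covers the others.

Each face of the closure is either one of the four outer faces of $T$, or arises from a face of some template by replacing each corner with a side of a child. So it has at most $K^2=n^{0.02}$ sides.

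The dual graph of a polyhedral template is the vertex–face incidence graph of its map. Its diameter is therefore at most $2n^{0.26}+2$. The dual graph of a sum template has diameter at most $2$. Substitution preserves adjacency of faces, and the outer faces of a node are faces of its parent's template. So every face of the closure is within distance $(K+1)(2n^{0.26}+2)$ of an outer face of $T$. This gives property 2.

**Step 3: hooks.** The horizontal sum of one crossing with a vertical sum of two crossings is a hook. Distinct nodes carrying this subtangle give disjoint hooks.

Explore the tree depth first. At each step, take one non-leaf node and reveal its template and the kinds of its children. Let $\xi$ and $\nu$ be its numbers of leaf and non-leaf children. For small $\epsilon>0$ there is $C\geq1$ with
$$\mathbb E(e^{\epsilon\xi-\nu}\mid\text{the past})\le C.$$
For sums this follows from the exponential tail. For polyhedral nodes, each child contributes an independent factor of mean $\pi_0e^\epsilon+(1-\pi_0)e^{-1}\le1$, where $\pi_0=\Pr(|T|=1)<1$.

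Suppose that $|T|=n-1$ and that the exploration ends within $N$ steps. Then $\sum\xi=n-1$ and $\sum\nu\le N$. By Markov's inequality, this has probability at most $C^Ne^{N-\epsilon(n-1)}$. That is exponentially small if $N=\lfloor c'n\rfloor$ with $c'$ small.

For each of the three non-leaf kinds, fix a normal tangle of that kind that has the hook as a subtangle. Let $b$ bound the numbers of non-leaf nodes in these three tangles. As long as the exploration continues, the next node carries the fixed tangle of its kind with conditional probability at least some $p_0>0$. In that case a new hook is found within the next $b$ steps.

Divide the first $N$ steps into blocks of length $b$ and compare with a binomial variable. The probability that the exploration lasts $N$ steps but finds fewer than $p_0N/(3b)$ hooks is at most $e^{-cN}$. This gives property 3. ∎

### Proof of Theorem 1

Take a diagram as in Proposition 5.1, with any orientation. Then $kH\le n^{0.3}$ and $m\ge cn$. So Theorem 2 applies for large $n$, and Lemma 3.2 gives $r\ge cn$.

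The plateau has one term if $r$ is even and two terms if $r$ is odd. Since $\Delta_L(-1)\ne0$, the symmetrized Seifert form is nondegenerate, so $\operatorname{sig}L\equiv r\pmod 2$. The Hirasawa–Murasugi bound follows.

Finally, $x\mapsto\log P(e^x)$ is convex and nonnegative, and its derivative is $\mu(e^x)$. So for $t<1$, by (1),
$$\mu(t)\log(1/t)\le\log P(1)\le n\log2.$$
In particular $\mu(n^{-1/4})<3n/\log n$. Thus every integer $j$ with $3n/\log n\le j\le r/2$ equals $\mu(t)$ for some $t\in[n^{-1/4},1]$. For such $t$ we have $mt\varphi^2\ge cn^{0.15}$. Lemma 4.3(a) and symmetry finish the proof. ∎

**Remark.** Theorem 2 applies to many knots. Start from any diagram as in Proposition 5.1, and repeatedly replace a crossing between two different components by a hook. Each replacement merges two components and does not reduce the number of disjoint hooks. In the resulting knot diagram, $n$, $k$ and the diameter of the dual graph have grown by at most a constant factor.

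## 6. Alternating 3-braids

### Notation

Put $s=t^{1/2}$ and $\delta=s-s^{-1}$. For a Laurent polynomial $f$ in $s$, write
$$\bar f(s)=f(s^{-1}),\qquad \partial f=\frac{f-\bar f}{\delta},\qquad [j]=\partial(s^j).$$

Let $\mathcal T$ consist of $0$ and all sums $\sum_{j\in J}g_j[j]$ in which every $g_j>0$ and $J=\{j_0,j_0+2,\dots,j_1\}$ with $j_0\ge1$. We call $J$ the *spectrum*. The nonzero elements of $\mathcal T$ are exactly the symmetric polynomials whose coefficient sequence in $t$ is positive and trapezoidal. The plateau has $j_0$ terms.

We use two facts.

* **(T1)** The sum of two nonzero elements of $\mathcal T$ lies in $\mathcal T$ if and only if their spectra contain numbers that differ by $0$ or $2$.
* **(T2)** $[i]\,\mathcal T\subset\mathcal T$ for $i\ge0$.

The first is clear. The second follows from the first and the identity
$$[i][j]=[i+j-1]+[i+j-3]+\dots+[|i-j|+1]\qquad(i,j\geq1).$$

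Let
$$A=\begin{pmatrix}s&1\\0&s^{-1}\end{pmatrix},\qquad B=\begin{pmatrix}s&0\\1&s^{-1}\end{pmatrix}.$$
We identify a word in $A,B$ with its matrix product. The trace of any word is a polynomial in $\operatorname{tr}A$, $\operatorname{tr}B$ and $\operatorname{tr}AB$, by the classical trace identities for $SL_2$. These three traces are invariant under $s\mapsto s^{-1}$. Hence
$$\partial\operatorname{tr}W=0\qquad\text{for every word }W. \tag{6}$$

### Matrix entries

Call $f$ *good* if $\partial f\in\pm\mathcal T$ and, for every $j\ge1$,
$$\partial(s^jf)\in\mathcal T\qquad\text{and}\qquad-\partial(s^{-j}f)\in\mathcal T .$$
The polynomials $0$ and $1$ are good.

**Lemma 6.1.** *If $\partial f\in\pm\mathcal T$ and the two displayed conditions hold for $j=1$, then $f$ is good.*

*Proof.* Replacing $f$ by $\bar f$ if necessary, we may assume $\alpha=\partial f\in\mathcal T$. Put $\beta=-\partial(s^{-1}f)\in\mathcal T$. Then $f=\beta+s\alpha$, so
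$$\partial(s^jf)=[j]\beta+[j+1]\alpha,\qquad-\partial(s^{-j}f)=[j]\beta+[j-1]\alpha .$$
By (T2), we may assume that $\alpha$ and $\beta$ are nonzero.

By hypothesis $\beta+[2]\alpha\in\mathcal T$. So by (T1) there are $a$ in the spectrum of $\alpha$ and $b$ in the spectrum of $\beta$ with $b-a\in\{\pm1,\pm3\}$. For $j\ge2$:

* the spectrum of $[j]\beta$ contains $j+b-1$, and also $j+b-3$ if $b\ge2$;
* the spectrum of $[j+1]\alpha$ contains $j+a$, and also $j+a-2$ if $a\ge2$;
* the spectrum of $[j-1]\alpha$ contains $j+a-2$.

For each of the four values of $b-a$, (T1) now applies to both sums. ∎

The next proof adapts an idea of Kantarcı Oğuz and Ravichandran [KR]. They proved rank unimodality of fence posets by closing a fence in several ways and using the symmetry of circular fences.

**Lemma 6.2.** *For every word $V$ and every $j\ge1$, we have $\partial(s^jV_{11})\in\mathcal T$.*

*Proof.* Let $x=(1,s^{-1})$ and $y=(s,1)^{\mathsf T}$, and put
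$$\Phi(V)=xVy=sV_{11}+V_{12}+V_{21}+s^{-1}V_{22}.$$
The standard basis vectors satisfy
$$e_1^{\mathsf T}B=se_1^{\mathsf T},\qquad e_1^{\mathsf T}A=sx,\qquad e_2^{\mathsf T}A=s^{-1}e_2^{\mathsf T},\qquad e_2^{\mathsf T}B=x,$$
$$Ae_1=se_1,\qquad Be_1=y,\qquad Be_2=s^{-1}e_2,\qquad Ae_2=s^{-1}y .$$
Removing letters from the two ends of $V$ gives the following descriptions, with $a,b\geq0$.

* If $V=B^aA^b$, then $V_{11}=s^{a+b}$. Otherwise $V=B^aAV'BA^b$, and $V_{11}=s^{a+b+1}\Phi(V')$.
* If $V=A^aB^b$, then $V_{22}=s^{-a-b}$. Otherwise $V=A^aBV'AB^b$, and $V_{22}=s^{-a-b-1}\Phi(V')$.
* If $V$ contains at most one $A$, then $V_{12}$ is zero or a power of $s$. Otherwise $V=B^aAV'AB^b$, and $V_{12}=s^{a-b}\Phi(V')$.

By the first item, it suffices to prove that $\Phi(V)$ is always good. We use induction on the length of $V$. Direct multiplication gives
$$\begin{aligned}
\operatorname{tr}(VBA)&=s\,\Phi(V)+s^{-2}V_{22},\\
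\operatorname{tr}(VAB)&=s^{-1}\Phi(V)+s^2V_{11},\\
\operatorname{tr}(VA)&=\Phi(V)-V_{12}.
\end{aligned}$$
Apply $\partial$, and use (6), the three descriptions above, and the induction hypothesis. We obtain
$$\begin{aligned}
\partial(s\,\Phi(V))&=-\partial(s^{-2}V_{22})\in\mathcal T,\\
-\partial(s^{-1}\Phi(V))&=\partial(s^2V_{11})\in\mathcal T,\\
\partial\Phi(V)&=\partial V_{12}\in\pm\mathcal T .
\end{aligned}$$
By Lemma 6.1, $\Phi(V)$ is good. ∎

### Proof of Theorem 3

Consider a braid word with $n_1\ge1$ letters $\sigma_1$ and $n_2\ge1$ letters $\sigma_2^{-1}$. By taking the mirror image and exchanging the generators if necessary, we may assume $d=n_1-n_2\ge0$.

Let $W$ be the corresponding word under $\sigma_1\mapsto A$ and $\sigma_2^{-1}\mapsto B$. For any word $V$, let $d(V)$ be its number of $A$'s minus its number of $B$'s.

The reduced Burau matrices of $\sigma_1$ and $\sigma_2^{-1}$, evaluated at $-t$, are simultaneously conjugate to $sA$ and $s^{-1}B$. Burau's formula [Bi] therefore shows that the symmetric normalization of $P$ is
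$$P_W=\frac{\operatorname{tr}W-s^d-s^{-d}}{\delta^2+1}.$$

The row vector $\rho=(\delta,1)$ satisfies
$$\rho A=s\rho,\qquad \rho B=s^{-1}\rho+(\delta^2+1)e_1^{\mathsf T}.$$
Applying these identities letter by letter gives
$$\rho We_1=\delta s^d+(\delta^2+1)\sum_{W=W'BW''}s^{d(W')}\,W''_{11},$$
where the sum runs over the occurrences of $B$ in $W$.

We also have $\rho We_1=\operatorname{tr}(WA)-s^{-1}\operatorname{tr}W$. By (6), it follows that $\partial(\rho We_1)=\operatorname{tr}W$. Since $\partial(\delta s^d)=s^d+s^{-d}$, we conclude that
$$P_W=\sum_{W=W'BW''}\partial\bigl(s^{d(W')}\,W''_{11}\bigr). \tag{7}$$
For example, $W=ABAB$ gives $[3]+2[1]$. Its coefficients are $1,3,1$, as required for the figure-eight knot.

Rotating $W$ cyclically does not change the link. Rotate it so that it starts just after a prefix that minimizes $d(\cdot)$. Since $d\ge0$, every prefix $V$ of the new word has $d(V)\ge0$. Hence $d(W')\ge1$ in every term of (7). By Lemma 6.2, every term lies in $\mathcal T$.

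If $W''$ has length $l$, then $W''_{11}$ has top term $s^l$ and no exponent below $-l$. So for the $i$-th occurrence of $B$, the spectrum of the corresponding term has maximum
$$d(W')+l=n_1+n_2+1-2i .$$
As $i$ runs from $1$ to $n_2$, these maxima decrease in steps of two and end at $d+1$. By (T1), $P_W\in\mathcal T$, and its plateau has at most $d+1$ terms.

The symmetrized Seifert form of the braid closure has size $n_1+n_2-2$. It has two definite diagonal blocks of opposite signs, of sizes $n_1-1$ and $n_2-1$. So $|\operatorname{sig}L|=d$. This proves both conjectures for closed alternating 3-braids.

Finally, Stoimenow [St1] classified the alternating links of braid index three. Each is a closed alternating 3-braid, a connected sum of two $(2,p)$ torus links, or a special alternating pretzel link $P(1,p,q,r)$. The connected sums have polynomial $[p][q]\in\mathcal T$, and the special alternating links are covered by [HMV]. Non-split links of braid index at most two have polynomial $[p]$. ∎
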